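# On 2d gravity water waves with submerged obstacles and trapped modes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study irrotational gravity waves in two dimensional deep water containing a fixed, fully submerged obstacle of arbitrary shape and size. If the obstacle has no trapped modes, all small localized data lead to global solutions, which decay at the rate $t^{-1/2}$ and undergo modified scattering. In general the trapped modes span a space of finite dimension $n$, and the same conclusions hold after adjusting $2n$ parameters in the data.

## 1. Introduction

### 1.1. Assumptions and main theorem

Let $K$ be a compact subset of $\mathbb C_-=\{y<0\}$ such that $\mathbb C_-\setminus K$ is connected. The gravity water wave system in $\Omega(t)=\{y<h(t,x)\}\setminus K$ is
$$h_t=G_K(h)\psi,\qquad \psi_t=-h-\frac{\psi_x^2}2+\frac{(G_K(h)\psi+h_x\psi_x)^2}{2(1+h_x^2)}.\tag{1.1}$$
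Here $G_K(h)\psi=(\phi_y-h_x\phi_x)|_{y=h}$, and $\phi$ minimizes the Dirichlet integral over $\Omega(t)$ among functions equal to $\psi$ on the surface. For smooth $K$, this means that $\phi$ is harmonic and single valued, with $\partial_n\phi=0$ on $\partial K$. We assume no regularity, symmetry, smallness or connectedness of $K$.

A *trapped mode* is an $L^2$ eigenfunction of $G_K:=G_K(0)$. Let $E$ be the real span of the trapped modes, and $\Pi$ the orthogonal projection onto $E$. Lemma 3.1 shows that $\dim E<\infty$.

**Theorem 1.1.** *Let $N=2000$. There are small absolute constants $\delta,\delta_0>0$, and for each $K$ a number $\varepsilon_0>0$, with the following property. Suppose that $\Pi h_0=\Pi\psi_0=0$ and*
$$\|(h_0,\psi_0)\|_{H^{N+2}}+\|x(h_0,\psi_0)\|_{H^2}\le\varepsilon\le\varepsilon_0 .\tag{1.2}$$
*Then there is $z_0\in E\times E$, with $|z_0|\lesssim\varepsilon^2$, such that the solution of (1.1) with data $(h_0,\psi_0)+z_0$ exists for all $t\ge0$ and satisfies*
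$$\|(h,\psi_x)\|_{C^{10}}\lesssim\varepsilon\langle t\rangle^{-1/2},\qquad \|h\|_{H^{N+1}}+\|\nabla\phi|_{y=h}\|_{H^{N+1/2}}\lesssim\varepsilon\langle t\rangle^{\delta}.\tag{1.3}$$
*Moreover, there is a function $\mathcal A=O(\varepsilon)$ such that, uniformly in $x\neq0$ and $t\ge1$,*
$$h(t,x)=\frac1{\sqrt t}\operatorname{Im}\Big[\mathcal A\big(\tfrac xt\big)\exp\Big(\frac{it^2}{4x}+\frac i2\Big(\frac t{2x}\Big)^5\big|\mathcal A\big(\tfrac xt\big)\big|^2\log t\Big)\Big]+O(\varepsilon t^{-1/2-\delta_0}).\tag{1.4}$$

When $E=\{0\}$, the theorem applies to all data satisfying (1.2). This is the case for a disc at any depth (Ursell [U]). It is also the case for smooth bodies contained in a wedge $\{y<-|x-x_0|\}$ (Simon–Ursell [SU]), hence for any smooth configuration placed deep enough.

Some pairs of submerged bodies do have trapped modes (McIver [Mc]). The linearized system then has time periodic solutions, which is why we adjust the data. In that case we claim neither uniqueness of $z_0$ nor anything about the other small data. The value of $N$ has not been optimized.

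### 1.2. Relation to the problem without obstacles

For $K=\emptyset$, almost global existence is due to Wu [W1]. Global existence was proved by Ionescu–Pusateri [IP] and Alazard–Delort [AD], and then at lower regularity in [IT, AIT]. An obstacle changes the linear part of the system by an operator which is not small. It also destroys the translation and scaling invariances used in these works.

We separate the equation into a translation invariant part, treated by a normal form, and a localized part, treated by improved local decay. This separation is used for Klein–Gordon equations with a potential by Germain, Pusateri and Zhang [GPZ]. Here local decay comes from a smoothing estimate in the sense of Kato [K], applied to the scaling derivative of the solution. It makes the velocity near $K$ integrable in time, and this is what the quasilinear energy estimates need.

We take the holomorphic formulation, the normal form (4.1), and the idea of correcting the linearized energy by a cubic term from Hunter, Ifrim and Tataru [HIT, IT]. The operator $\mathcal P$, its energy, and the functions $\alpha+2\operatorname{Re}W$ and $PD_tW$ in Section 6 come from Wu [W1, W2]. All the corresponding estimates are proved below, with the obstacle included. Selecting data to suppress discrete modes goes back at least to [TY]; see [CMM] for a topological selection.

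### 1.3. Background

The linear theory of waves around fixed bodies is classical [KMV]. Maity, Ocqueteau and Tucsnak [MOT] recently proved linear local energy decay around a partially immersed body. For the nonlinear system, local well-posedness holds in very general domains [ABZ], see also [Mo], and existence on long finite intervals is studied in [MG, FM]. Nonlinear local energy estimates without obstacles appear in [AlIT].

The closest global result is that of Su, Su and Wang [SSW] on a pair of point vortices. There the influence on the surface is integrable in time because the vortices move away from it. To our knowledge, no global result was available for (1.1) with a fixed body, with or without trapped modes.

### Notation

We write $P$ for the projection onto negative frequencies, $\bar P=I-P$, $\Lambda=|D|^{1/2}$, and $P_\lambda=\varphi_\lambda(|D|)$, $\lambda\in2^{\mathbb Z}$, for Littlewood–Paley projections. A function is *holomorphic* if $Pf=f$. It then extends to $\mathbb C_-$ and satisfies $if_\alpha=|D|f$.

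Fix discs $K\subset\mathcal D_0\Subset\mathcal D_1\Subset\mathcal D_2\Subset\mathcal D_3\Subset\mathbb C_-$. If $\Gamma$ is holomorphic outside $\mathcal D_1$ and vanishes at infinity, we set $\|\Gamma\|_e=\sup_{\mathbb C\setminus\mathcal D_1}|\Gamma|$. On $\mathbb R$, such a function is antiholomorphic and $|\partial^j\Gamma|\lesssim\langle\alpha\rangle^{-1-j}\|\Gamma\|_e$.

For a holomorphic pair $U=(W,Q)$, let $\Pi U=(\Pi\operatorname{Im}W,\Pi\operatorname{Re}Q)$ and
$$\|U\|_{\mathcal H}=\|(W,\Lambda Q)\|_{H^{-3}},\qquad \|U\|_{\rm loc}=\|\langle\alpha\rangle^{-3/4}(W,Q_\alpha)\|_{H^{-5}},$$
$$\|U\|_{\mathcal Y_T}=\sup_\lambda\lambda^{-1/4}\langle\lambda\rangle^{-3}\|P_\lambda(W,\Lambda Q)\|_{L^\infty_\alpha L^2(0,T)}.$$
Then $\|U\|_{\rm loc}\lesssim\|U\|_{\mathcal H}$. Summing in $\lambda$, the $L^2(0,T)$ norm of $\|U\|_{\rm loc}$ is $\lesssim\|U\|_{\mathcal Y_T}$.

If $\hat v$ is a Schwartz function times $\mathbf 1_{[0,\infty)}$, then $v=c(\alpha-i)^{-1}+O(\langle\alpha\rangle^{-2})$, together with its derivatives. The first term integrates to zero against holomorphic functions. Therefore
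$$\Big|\int Wv\Big|+\Big|\int Q_\alpha v\Big|+\sup_{\mathcal D_3}(|W|+|Q_\alpha|)\lesssim\|U\|_{\rm loc}.\tag{1.5}$$
Implicit constants may depend on $K$ and $\delta$.

### 1.4. Organization of the article

Section 2 derives the equations, and Section 3 contains the linear theory. Section 4 reduces the theorem to the bootstrap Proposition 4.1. Its proof consists of local decay (Section 5), energy estimates (Section 6), pointwise decay (Section 7) and a bound for the trapped modes (Section 8).

## 2. The equations in holomorphic coordinates

### 2.1. Local theory

We use [ABZ, Theorem 1.2], which allows arbitrary connected containers. Suppose that initially $h,\psi\in H^{N+1}$ and $\nabla\phi|_{y=h}\in H^{N+1/2}$, that the surface is at positive distance from $K$, and that the Taylor coefficient has a positive lower bound. Then (1.1) has a unique local solution, continuous in these spaces. By the a priori and contraction estimates of [ABZ, Sections 4–6], the time of existence depends only on these bounds, and solutions obeying uniform bounds depend continuously on their data in lower norms.

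All our surfaces have small slope. Let $Z=\alpha+W$, with $W\in H^{N+1}$ holomorphic, be the conformal map from $\mathbb C_-$ onto the whole region $\{y<h\}$. It is obtained by solving $\operatorname{Im}W=h(\alpha+\operatorname{Re}W)$. Set
$$Q=2P[\psi(\operatorname{Re}Z)],\quad U=(W,Q),\quad w=W_\alpha,\quad q=Q_\alpha,\quad J=|Z_\alpha|^2,\quad Y=1-1/Z_\alpha .$$

### 2.2. The potential of the obstacle

Let $\Phi$ be the complex potential in these coordinates, so that $\operatorname{Re}\Phi=\phi\circ Z$. Write $\mathcal O(\cdot)$ for spaces of bounded holomorphic functions.

**Lemma 2.1.** *On $\mathbb R$,*
$$\Phi=Q+\Gamma-\bar\Gamma,\qquad\Gamma=\mathsf T(W)q,\qquad\Gamma(\infty)=0.$$
*Here $\mathsf T(W):\mathcal O(\mathcal D_1)\to\mathcal O(\mathbb C\setminus\overline{\mathcal D_0})$ is bounded and real linear, and depends smoothly on small $W\in\mathcal O(\mathcal D_1)$.*

*Proof.* Let $\chi\in C_c^\infty(\mathcal D_0)$ equal $1$ near a disc containing $K$. The function $v=\phi\circ Z-\operatorname{Re}Q$ vanishes on $\mathbb R$. Since $\operatorname{Re}Q$ is harmonic in all of $\mathbb C_-$,
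$$\int\nabla v\cdot\nabla\varphi=-\int\nabla\operatorname{Re}Q\cdot\nabla(\chi\varphi)$$
for all finite energy $\varphi$ vanishing on $\mathbb R$, the integrals being over $\mathbb C_-\setminus Z^{-1}(K)$. The right side is a bounded functional by Poincaré's inequality on $\operatorname{supp}\nabla\chi$.

Pull back by $\mathrm{id}+\chi(Z^{-1}-\mathrm{id})$. This gives a coercive problem on $\mathbb C_-\setminus K$. By Cauchy's estimates, its coefficients and right side depend smoothly on $W,q\in\mathcal O(\mathcal D_1)$, and hence so does $v$.

Testing with $\chi$ shows that $v$ has no flux through $\partial\mathcal D_0$. Extend $v$ by odd reflection. The singularity at infinity is removable, because the energy is finite. Outside $\mathcal D_0$ and its mirror image, $v$ is therefore the real part of a holomorphic function vanishing at infinity. We let $\Gamma$ be the part of its Cauchy decomposition which is singular in $\mathcal D_0$. ∎

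We write
$$\mathsf T_0=\mathsf T(0),\qquad g=\Gamma_\alpha-\bar\Gamma_\alpha,\qquad V=\Phi_\alpha/Z_\alpha,\qquad \gamma=\bar PV=\bar P[\Gamma_\alpha/Z_\alpha].$$

### 2.3. The evolution

Let $D_t=\partial_t+b\partial_\alpha$ be the material derivative. The kinematic condition, Bernoulli's law and its tangential derivative read
$$D_tZ=\bar V,\qquad D_t\operatorname{Re}\Phi=\tfrac12|V|^2-\operatorname{Im}W,\qquad D_tV=i-iA\bar Z_\alpha .\tag{2.1}$$
Here $b$ and $A$ are real, and $A|Z_\alpha|$ is the inward normal derivative of the pressure. Since $F:=-W_t/Z_\alpha$ is holomorphic, the first equation gives
$$b=F+\bar\Phi_\alpha/J,\qquad F=P[(q-\bar q+2g)/J],\qquad Pb=P[V/\bar Z_\alpha].\tag{2.2}$$
The second becomes $\operatorname{Re}(Q_t+Fq-iW)+(|q|^2-|g|^2)/2J=0$. Hence
$$W_t+q=2\bar\Gamma_\alpha+N_1,\qquad Q_t-iW=N_2,\tag{2.3}$$
where
$$N_1=P[(q-\bar q+2g)(1-J^{-1})]-Fw,\qquad N_2=-Fq-P[(|q|^2-|g|^2)/J].\tag{2.4}$$

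### 2.4. The scaling derivative

If $\Gamma$ is regarded as an independent unknown, (2.1)–(2.4) are invariant under
$$(W,Q,\Gamma)\mapsto(\kappa^{-1}W,\kappa^{-3/2}Q,\kappa^{-3/2}\Gamma)(\sqrt\kappa\, t,\kappa\alpha).$$
**A dot always denotes the derivative in $\kappa$ at $\kappa=1$.** With $S=\frac t2\partial_t+\alpha\partial_\alpha$, we have $\dot W=(S-1)W$, $\dot Q=(S-\frac32)Q$ and $\dot\Gamma=(S-\frac32)\Gamma$. Set
$$\rho=\operatorname{Im}(\dot W\bar Z_\alpha),\qquad r=\operatorname{Re}(\dot Q-V\dot W).$$
At $t=0$ we have $\rho=(xh_x-h)\operatorname{Re}Z_\alpha$ and $r=x\psi_x-\frac32\psi-\phi_y(xh_x-h)$. For our data, $(\rho,r)(0)$ is thus $O(\varepsilon)$ in $L^2\times H^1$.

**Lemma 2.2.** *The pair $(\rho,r)$ is continuous in time with values in $L^2\times H^{1/2}$, and*
$$D_tr=-A\rho,\qquad\rho_t+(b\rho)_\alpha=|D|r+\mathsf j,\qquad \mathsf j=-2\operatorname{Im}\partial_\alpha(\dot\Gamma-\bar P[\gamma\dot W]),\tag{2.5}$$
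$$\dot W=2iZ_\alpha P[\rho/J],\qquad\dot Q=2P[r+\operatorname{Re}(V\dot W)].\tag{2.6}$$

*Proof.* Let $\Xi=\dot\Phi-V\dot W$. Then $r=\operatorname{Re}\Xi$ and $\Xi_\alpha=\dot VZ_\alpha-V_\alpha\dot W$. From (2.1),
$$D_t\dot W=\dot{\bar V}-\dot bZ_\alpha,\qquad (D_t+b_\alpha)\bar Z_\alpha=V_\alpha,\qquad D_t\operatorname{Re}\dot\Phi=\operatorname{Re}(V\dot{\bar V}-\dot bVZ_\alpha)-\operatorname{Im}\dot W .$$
These give $D_tr=-A\rho$ and $(D_t+b_\alpha)\rho=-\operatorname{Im}\Xi_\alpha$. The antiholomorphic part of $\Xi$ is $\dot\Gamma-\bar P[\gamma\dot W]$, so (2.5) follows.

So far $\rho$ and $r$ lie only in $\langle\alpha\rangle H^5$, on which $|D|$ is well defined. Also $\mathsf j\in C_tL^2$, because $\gamma=O(1/\alpha)$. Multiply (2.5) by $\chi=(1+i\eta\alpha)^{-1}$. The function $\chi'/\chi$ and its derivatives are $O(\eta)$. So is the $L^2$ operator norm of $[|D|,\chi]\chi^{-1}=-i\eta\chi[|D|,\alpha]$. Gronwall's lemma for $\int A|\chi\rho|^2+|\Lambda(\chi r)|^2+|\chi r|^2$ gives a bound which is uniform as $\eta\to0$. Continuity follows by mollification.

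Finally, $\dot W/Z_\alpha$ and $\dot Q$ are holomorphic and tend to $0$ at $-i\infty$. They are therefore determined by their imaginary and real parts respectively, which gives (2.6). ∎

## 3. Spectral theory and linear decay estimates

### 3.1. Trapped modes

Let $\mathsf B\psi=2P\psi_\alpha|_{\partial\mathcal D_2}\in L^2(\partial\mathcal D_2;\mathbb R^2)$. By Cauchy's theorem, $2\operatorname{Im}\Gamma_\alpha=\mathsf B^*m$ for some $m$ with $\|m\|\lesssim\|\Gamma\|_e$. Linearizing (2.3) thus gives
$$G_K=|D|-\mathsf B^*\mathsf M\mathsf B\tag{3.1}$$
with $\mathsf M$ bounded. Since $G_K$ is symmetric and nonnegative, we may take $\mathsf M$ symmetric. We complexify all spaces.

The Fourier kernel of $\mathsf B$ is smooth on each closed half line, vanishes at $0$, and decays exponentially with its derivatives. We call such kernels and functions *admissible*. It follows that
$$\mathsf R(\kappa):=\mathsf B(|D|-\kappa)^{-1}\mathsf B^*=\int_0^\infty\frac{\mathsf d(k)}{k-\kappa}dk,\qquad\langle\mathsf d(k)m,m\rangle=\sum_\pm|\widehat{\mathsf B^*m}(\pm k)|^2 .$$
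This operator is compact and $O(\langle\kappa\rangle^{-1})$. It is norm continuous up to $[0,\infty)$ from either side.

**Lemma 3.1.** *The operator $I-\mathsf M\mathsf R(0)$ is invertible, $\dim E<\infty$, and $G_K>0$ on $E$. For $e\in E$ the function $\hat e$ is admissible. In particular $\partial^j\bar Pe=O(\langle\alpha\rangle^{-2-j})$.*

*Proof.* If $\psi\in H^1$ and $G_K\psi=0$, the harmonic extension of $\psi$ has zero energy, so $\psi=0$. If $m=\mathsf M\mathsf R(0)m$, then $\psi=|D|^{-1}\mathsf B^*m$ is such a function. Hence $m=\mathsf M\mathsf B\psi=0$, and Fredholm's alternative gives the first claim.

Let $G_Ke=\kappa e$ with $\|e\|_2=1$, and set $m=\mathsf M\mathsf Be$. Then $\hat e=\widehat{\mathsf B^*m}/(|\xi|-\kappa)$, so the numerator vanishes at $\pm\kappa$. Thus $\hat e$ is admissible and $m=\mathsf M\mathsf R(\kappa+i0)m$. This confines $\kappa$ to a compact subset of $(0,\infty)$. The formula for $\hat e$ then bounds $\|\langle\alpha\rangle e\|_{H^1}$ uniformly. An orthonormal family of eigenfunctions is therefore precompact, hence finite. ∎

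### 3.2. Local smoothing

**Proposition 3.2.** *Let $U\in C([0,T];\mathcal H)$ be a holomorphic solution of*
$$W_t+Q_\alpha=2\bar\Gamma_\alpha+R_1,\qquad Q_t-iW=R_2,\qquad\Gamma=\mathsf T_0Q_\alpha+\sigma .$$
*Then, uniformly in $T$,*
$$\|U\|_{L^\infty\mathcal H}+\|U\|_{\mathcal Y_T}\lesssim\|U(0)\|_{\mathcal H}+\|R\|_{L^1\mathcal H}+\big\|\,\|\sigma\|_e+|\Pi U|\,\big\|_{L^2(0,T)}.\tag{3.2}$$
*At each time we also have*
$$\sup_{\mathcal D_1}|Q_\alpha|\lesssim\sup_{\mathcal D_2}|W_t-R_1|+\|\sigma\|_e .\tag{3.3}$$

*Proof.* With $h=\operatorname{Im}W$ and $\psi=\operatorname{Re}Q$, the system reads
$$h_t=|D|\psi-\mathsf B^*m+\operatorname{Im}R_1,\qquad\psi_t=-h+\operatorname{Re}R_2,\qquad m=\mathsf M\mathsf B\psi+m_\sigma,$$
where $\|m_\sigma\|\lesssim\|\sigma\|_e$. Apply $\mathsf B|D|^{-1}$ to the first equation and invert $I-\mathsf R(0)\mathsf M$. Since $\mathsf B|D|^{-1}\operatorname{Im}f=-f|_{\partial\mathcal D_2}$ for holomorphic $f$, we obtain (3.3).

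*Reduction to a bound for $m$.* Plancherel's theorem in $t$ gives
$$\|P_\lambda e^{\pm it\Lambda}u\|_{L^\infty_\alpha L^2_t}\lesssim\lambda^{1/4}\|P_\lambda u\|_2.$$
By Minkowski's inequality, (3.2) holds for the solution $(h^0,\psi^0)$ which has the same data and the same $R$, but $m=0$.

The response to the source $\mathsf B^*m$ is $O(\|m\|_{L^2_t})$ in $L^\infty\mathcal H$, by duality. For its $\mathcal Y_T$ norm, take the Laplace transform in time. The resulting multipliers are
$$\int\frac{\varphi_\lambda(k)\mathbf b(k)e^{-ik\alpha}}{\tau\mp\sqrt k}\,dk,\qquad\operatorname{Im}\tau<0,$$
with $\mathbf b$ admissible. They are $O(\lambda^{1/4})$ uniformly in $\alpha$ and $\tau$. This is clear when $|\tau|\gg\sqrt\lambda$. Otherwise, write $(\tau\mp\sqrt k)^{-1}=(\tau\pm\sqrt k)/(\tau^2-k)$ and use that the Fourier transform of $k\mapsto(\tau^2-k)^{-1}$ is uniformly bounded. It remains to bound $\|m\|_{L^2_t}$.

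*The Volterra equation.* We add and subtract a damping term on $E$. Let $\mathsf B_1=(\mathsf B,\Pi)$, which is admissible, and define $\mathsf R_1$ and $\mathsf d_1$ accordingly. The vector $m_1=(m,0)$ satisfies $m_1=(\mathsf M\mathsf B\psi,\Pi h)+(m_\sigma,-\Pi h)$. Inserting Duhamel's formula gives a Volterra equation with bounded kernel, whose Laplace transform is
$$(I-\mathsf M_1(\tau)\mathsf R_1(\tau^2))\hat m_1=\hat m_0,\qquad\mathsf M_1(\tau)=\mathsf M\oplus(-i\tau).$$
Here $m_0=(\mathsf M\mathsf B\psi^0+m_\sigma,\Pi h^0-\Pi h)$, extended by zero after $T$. Its $L^2$ norm is bounded by the right side of (3.2).

The operator $\mathsf M_1\mathsf R_1$ is compact, continuous on $\operatorname{Im}\tau\le0$, holomorphic in the interior, and tends to zero at infinity. By the Paley–Wiener theorem, it suffices to exclude nonzero solutions of $v=\mathsf M_1(\tau)\mathsf R_1(\tau^2)v$.

For $\tau=0$ this is Lemma 3.1. Otherwise, $u=(|D|-\tau^2)^{-1}\mathsf B_1^*v$ solves
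$$(G_K-\tau^2+i\tau\Pi)u=0.$$
If $\operatorname{Im}\tau<0$, pairing with $i\tau u$ and taking real parts gives $u=0$. If $\tau\ne0$ is real, the imaginary part of $\langle\mathsf R_1v,v\rangle$ gives
$$\pi\langle\mathsf d_1(\tau^2)v,v\rangle+|\tau|\,|\Pi u|^2=0.$$
Then $u\in H^1$ is an eigenfunction orthogonal to $E$, so again $u=0$. In both cases $v=\mathsf M_1\mathsf B_1u=0$. ∎

### 3.3. Stationary phase

For $t\ge1$ set $\omega=t/2\alpha$. In functions of $\alpha$, the letter $k$ stands for $\omega^2$. Define
$$\mathcal I_\pm f=\frac1{\sqrt{2\pi}}\int_0^\infty e^{\pm it\sqrt k-ik\alpha}f(k)\,dk,\qquad\mathcal M_\pm f=\frac2{\sqrt t}e^{it^2/4\alpha\mp i\pi/4}k^{3/4}f(k)\mathbf 1_{\pm\alpha>0}.$$
Both are isometries of $L^2$. Let $\|f\|_*=\|f\|_2+\|kf'\|_2$.

**Lemma 3.3.** *If $f$ is supported in $k\sim\lambda$, then*
$$\|\mathcal I_\pm f\|_\infty+\|\mathcal M_\pm f\|_\infty\lesssim t^{-\frac12}\lambda^{\frac14}\|f\|_2^{\frac12}\|f\|_*^{\frac12},\qquad\|(\mathcal I_\pm-\mathcal M_\pm)f\|_\infty\lesssim t^{-\frac34}\lambda^{\frac18}\|f\|_* .$$

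*Proof.* Rescale to $\lambda=1$. The first bound follows from van der Corput's lemma and $\|\hat f\|_1^2\lesssim\|f\|_2\|f'\|_2$.

For the second, if there is no stationary point $k_0\sim1$, integrate by parts once. Otherwise, subtract $f(k_0)$ times a fixed bump function, to which classical stationary phase applies. The rest is $O(|k-k_0|^{1/2}\|f\|_*)$. Estimate it directly for $|k-k_0|\le t^{-1/2}$, and integrate by parts elsewhere. ∎

## 4. The main nonlinear decomposition and bootstrap

### 4.1. The normal form

Let $X=2\operatorname{Re}W$ and $\nu=q\bar w-\bar qw$, and set
$$\tilde U=(\tilde W,\tilde Q)=(W-P[Xw],\,Q-P[Xq]).\tag{4.1}$$
Then (2.3) gives
$$\tilde W_t+\tilde Q_\alpha=2\bar\Gamma_\alpha+R_1,\qquad\tilde Q_t-i\tilde W=R_2,\tag{4.2}$$
where, with $N_1'=N_1+2\bar\Gamma_\alpha$,
$$R_1=N_1-P\nu-P[2w\operatorname{Re}N_1'+X\partial_\alpha N_1'],$$
$$R_2=N_2+q^2+P|q|^2-P[2q\operatorname{Re}N_1'+X\partial_\alpha N_2].$$
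Apart from terms containing $\Gamma$, the quadratic parts of $F$, $N_1$ and $N_2$ are $-qw-P\nu$, $P\nu$ and $-q^2-P|q|^2$. Expanding one order further, the cubic parts of $R_1$ and $R_2$ without $\Gamma$ are
$$\begin{aligned}\mathcal C_1&=-P[wP\nu+\bar w\nu+XP\nu_\alpha],\\ \mathcal C_2&=P\big[q^2w+|q|^2(w+\bar w)+2Xqq_\alpha+q\bar P\nu+XP(|q|^2)_\alpha\big].\end{aligned}\tag{4.3}$$
Each term of $R_j-\mathcal C_j$ is built by products and at most two nested projections. Its factors are $W,w,q,\Gamma_\alpha$, their conjugates and first derivatives, and smooth functions of $(w,\bar w)$. Such a term either has degree at least four, or has degree at least two and contains $\Gamma$.

The trapped component $z=\Pi U$ solves
$$z'=\mathsf Lz+\mathsf s,\qquad\mathsf s=\Pi(2\partial_\alpha\bar\sigma_0+N_1,N_2),\qquad\sigma_0=(\mathsf T(W)-\mathsf T_0)q .\tag{4.4}$$
Here $\mathsf L(h,\psi)=(G_K\psi,-h)$. On $E\times E$ it is invertible and generates a bounded group.

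### 4.2. The bootstrap

We fix $\delta$ small, then $C_*$ large, and finally $\varepsilon$ small. Implicit constants do not depend on $C_*$, $\varepsilon$ or $T$. Set $\varepsilon_1=C_*\varepsilon$, so that $\varepsilon_1^2\ll\varepsilon$, and
$$\mathfrak c=\varepsilon_1\langle t\rangle^{-1/2},\qquad\mathfrak n=\varepsilon_1\langle t\rangle^\delta,\qquad\mathfrak y=\|U\|_{\rm loc}+\|\dot U\|_{\rm loc}.$$

**Proposition 4.1.** *Consider data of size $O(\varepsilon)$ in the norm (1.2). Assume that on $[0,T]$*
$$\|W\|_{H^{N+1}}+\|V\|_{H^{N+1/2}}+\|(\Lambda Q,\rho,\Lambda r)\|_2+\|\mathfrak y\|_{L^2(0,t)}\le\mathfrak n,\tag{4.5}$$
$$\|W\|_{C^{400}}+\|q\|_{C^{400}}\le\mathfrak c,\tag{4.6}$$
$$|z'|\le\varepsilon\langle t\rangle^{-3/2+\delta}.\tag{4.7}$$
*Then:*

*(i) The bounds (4.5) and (4.6) hold with their right sides halved.*

*(ii) If $z'(T)=0$, then $|z'|\lesssim\varepsilon_1^2\langle t\rangle^{-3/2+\delta}$ on $[0,T]$.*

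*Proof of Theorem 1.1 from Proposition 4.1.* By Lemma 3.1, the data $(h_0,\psi_0)+z_0$ have size $O(\varepsilon)$ when $|z_0|<\varepsilon$. Let $\mathcal U$ be the set of pairs $(T,z_0)$, with $T\geq 0$ and $|z_0|<\varepsilon$, for which the solution exists on $[0,T]$ and satisfies (4.7) strictly.

By (i) and continuity in time, (4.5) and (4.6) persist as long as (4.7) does. On finite intervals they control all the quantities in Section 2.1, so the solution cannot break down before (4.7) fails. By continuous dependence, $\mathcal U$ is relatively open and $(T,z_0)\mapsto z'(T)$ is continuous on it.

At $t=0$ we have $(\operatorname{Im}W,\operatorname{Re}Q)=(h,\psi)+O_{L^2}(\varepsilon^2)$, and hence $z'(0)=\mathsf Lz_0+O(\varepsilon^2)$. At a zero of $z'(T)$, part (ii) therefore gives $|z_0|\lesssim\varepsilon_1^2$, and it gives (4.7) with $\varepsilon/2$ in place of $\varepsilon$. The zeros with $T$ in a bounded interval thus form a compact subset of $\mathcal U$.

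It follows that the Brouwer degree of $z_0\mapsto z'(T)$ on the slices of $\mathcal U$ does not depend on $T$. It equals $\pm1$ at $T=0$, so there is a zero for every $T$. A limit point of these zeros as $T\to\infty$ gives a global solution satisfying (4.5)–(4.7). The change of variables $x=\alpha+\operatorname{Re}W$ yields (1.3), and (1.4) is derived in Section 7. If $E=\{0\}$, only (i) is needed. ∎

From now on we assume (4.5)–(4.7).

### 4.3. Basic a priori bounds

We measure the flow near the obstacle by
$$\ell_0=\sup_{\mathcal D_1}|q|\gtrsim\|\Gamma\|_e,\qquad\ell=\sum_{j\le4}\|\partial_t^j\Gamma\|_e .$$
Let $\mathrm{lg}=\log(2+t)$ and
$$|f|_m=\sum_{i+j\le m}\big(\|\partial_t^i\partial_\alpha^jf\|_\infty+\langle t\rangle^{-2}\|\partial_t^i\partial_\alpha^jf\|_2\big).$$
This is an algebra norm. A dyadic decomposition, with Bernstein's inequality below frequency $\langle t\rangle^{-4}$, gives
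$$|Pf|_m\lesssim\mathrm{lg}\,|f|_{m+1},\qquad|\partial_\alpha Pf|_m\lesssim|f|_{m+2}.\tag{4.8}$$
Only spatial derivatives are lost here.

**Lemma 4.2.** *We have*
$$|W|_{100}+|q|_{100}+\sum_{j\le100}\|\partial_t^j\Gamma\|_e+|(V,Y,F,b,A-1)|_{20}\lesssim\mathfrak c,\tag{4.9}$$
$$\|\dot W\|_2+\|\Lambda\dot Q\|_{H^{-1/2}}+\mathfrak y\lesssim\mathfrak n,\qquad\|U-\tilde U\|_{\mathcal H}+\|\dot U-\dot{\tilde U}\|_{\mathcal H}\lesssim\mathfrak c\mathfrak n,\tag{4.10}$$
$$t\sup_{\mathcal D_2}(|W_t|+|q_t|)+\|\dot\Gamma\|_e\lesssim\mathfrak y,\qquad\|\dot\Gamma-\mathsf T_0\dot q\|_e\lesssim\|U\|_{\rm loc}+\mathfrak c\mathfrak n,\tag{4.11}$$
$$\|\mathcal C_j\|_{H^1}\lesssim\mathfrak c^2\mathfrak n,\qquad\|R_j-\mathcal C_j\|_{H^1}\lesssim\mathfrak c^3\mathfrak n+\mathfrak c\ell_0,\qquad\|\hat R_j\|_\infty\lesssim(\mathfrak c\mathfrak n+\ell_0)\mathfrak n,\tag{4.12}$$
$$\|(R_j,\ N_1-P\nu,\ N_2+q^2+P|q|^2)\|_{C^1}\lesssim(\mathfrak c^3+\mathfrak c\ell_0)\,\mathrm{lg}^2 .\tag{4.13}$$

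*Proof.* Since $q=VZ_\alpha-g$, we have $\|q\|_{H^N}\lesssim\mathfrak n$. We obtain (4.9) by induction on the number of time derivatives, using (2.3), Lemma 2.1 and (4.8). Each time derivative costs at most three spatial ones. Logarithms occur only in nonlinear terms, where $\mathfrak c\,\mathrm{lg}\lesssim1$ absorbs them.

The bounds (4.10) follow from (2.6) and (4.1).

On $\mathcal D_2$, (1.5) and Cauchy's estimates give $\frac t2(W_t,q_t)=(\dot W,\dot q)+O(\|U\|_{\rm loc})$. Then (4.11) follows from
$$\dot\Gamma=\mathsf T(W)\tfrac t2q_t+d\mathsf T(W)[\tfrac t2W_t]\,q+O(\ell_0).$$

For the first two bounds in (4.12), put an innermost factor in $L^2$, choosing $\Gamma$ if it is present, and put the others in $L^\infty$. For the third, drop the outer projection and use $L^2\cdot L^2\subset L^1$. Finally, (4.13) follows from (4.8). ∎

## 5. The localized interaction

This section shows that the flow near $K$ is integrable in time.

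### 5.1. Pointwise local decay

Apply (3.3) to (2.3), with $\sigma=\sigma_0=O(\mathfrak c\ell_0)$. Use (4.11) and (4.13), and absorb the terms $\mathfrak c\ell_0\,\mathrm{lg}^2$ on the left. For $t\le1$, use (1.5) instead. This gives
$$\ell_0\lesssim\langle t\rangle^{-1}\mathfrak y+\|P\nu\|_\infty+\varepsilon_1^2\langle t\rangle^{-5/4}\lesssim\langle t\rangle^{-1}\mathfrak n .\tag{5.1}$$

### 5.2. Profiles and null forms

Let $u_\pm=\tilde W\pm\Lambda\tilde Q$, and define the profiles by $u_\pm=\mathcal I_\pm f_\pm$. By (4.2),
$$(\partial_t\mp i\Lambda)u_\pm=2\bar\Gamma_\alpha+R_1\pm\Lambda R_2 .\tag{5.2}$$
The right side is $O_{L^2}(\mathfrak n/\langle t\rangle)$, by (4.12) and (5.1). Since $Su_\pm=\mathcal I_\pm(\frac t2\partial_t-k\partial_k-1)f_\pm$, we find
$$\mathfrak m:=\sum_\pm\|\langle k\rangle^{N-1}f_\pm\|_2\lesssim\mathfrak n,\qquad\|\langle k\rangle^{-3}k\partial_kf_\pm\|_2\lesssim\mathfrak n,\qquad|f_\pm|\lesssim\mathfrak n\,k^{-\frac12}\langle k\rangle^{2-\frac N2}.\tag{5.3}$$
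Set $\mathsf W=\frac12(\mathcal M_+f_++\mathcal M_-f_-)$. Then $\langle k\rangle^{401}\mathsf W$ is $O(\mathfrak n)$ in $L^2$ and $O(\mathfrak nt^{-1/2})$ in $L^\infty$.

**Lemma 5.1.** *For $t\ge1$ and $j\le400$,*
$$\|\partial^jW-(-ik)^j\mathsf W\|_\infty+\|\partial^jq+i\omega(-ik)^j\mathsf W\|_\infty\lesssim\mathfrak m^{\frac14}\mathfrak n^{\frac34}t^{-\frac58}+\varepsilon_1^2t^{-\frac34}.\tag{5.4}$$
*For all $t\in[0,T]$,*
$$\|(P\nu,\bar P\nu,P(|q|^2)_\alpha)\|_{C^5}\lesssim\varepsilon_1^2\langle t\rangle^{-10/9}.\tag{5.5}$$

*Proof.* Take the geometric mean of the two bounds in Lemma 3.3. This gives
$$\|(\mathcal I_\pm-\mathcal M_\pm)\varphi_\lambda f_\pm\|_\infty\lesssim t^{-5/8}\lambda^{3/16}\langle\lambda\rangle^{5/2-N/4}\mathfrak m^{1/4}\mathfrak n^{3/4},$$
and likewise after inserting a power $k^s$, $0\le s\le401$, at the cost of $\lambda^s$. Summing in $\lambda$ proves (5.4) for $\tilde W$ and $\tilde Q_\alpha$.

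Interpolation gives $\|(W,q)\|_{C^{403}}\lesssim\mathfrak c^{9/10}\mathfrak n^{1/10}$. By (4.8), the quadratic corrections in (4.1) are then $O(\varepsilon_1^2t^{-3/4})$ in $C^{401}$. This proves (5.4).

The expressions $\nu$ and $(|q|^2)_\alpha$, and their derivatives, vanish when each factor is replaced by its approximation in (5.4). They are therefore $O(\mathfrak n^2t^{-9/8})$ in $C^6$, and (4.8) gives (5.5). For $t\le1$, (5.5) follows from (4.9). ∎

### 5.3. Integrated local decay

**Proposition 5.2.** *For $t\le T$,*
$$\|U\|_{\mathcal H}+\|\tilde U\|_{\mathcal Y_t}+\|\dot{\tilde U}\|_{\mathcal Y_t}+\|\mathfrak y\|_{L^2(0,t)}\lesssim\varepsilon\langle t\rangle^\delta .\tag{5.6}$$
*Moreover,*
$$\int_0^T\langle t\rangle^{1/20}\ell_0\,dt\lesssim\varepsilon,\qquad\sup_{[0,T]}\ell+\int_0^T\ell\,dt\lesssim C_*^{-1/10}\varepsilon_1 .\tag{5.7}$$

*Proof.* By (4.5), (5.1), (5.5) and Cauchy–Schwarz on dyadic intervals,
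$$\int_0^T\ell_0\lesssim\varepsilon_1,\qquad\int_0^t\mathfrak c\mathfrak y+\|\mathfrak c\mathfrak n\|_{L^2(0,t)}\lesssim\varepsilon_1\mathfrak n .\tag{5.8}$$

*Estimate of $\tilde U$.* We apply (3.2) to (4.2), with $\sigma=\sigma_0+\mathsf T_0\partial_\alpha P[Xq]=O(\mathfrak c^2)$. Since $\bar Pe\in L^1$ for $e\in E$, we have $|\mathsf s|\lesssim\mathfrak c^2$. Hence (4.4) gives $|\Pi\tilde U|\lesssim|z'|+\mathfrak c^2$. By (4.10) and (4.12), we obtain the part of (5.6) which involves no dots.

*Estimate of $\dot{\tilde U}$.* We apply (3.2) to the dotted version of (4.2). By (4.10) and (4.11), the corresponding $\sigma$ is $O(\|U\|_{\rm loc}+\mathfrak c\mathfrak n)$. By (1.5) and Lemma 3.1,
$$\Pi\dot{\tilde U}=\tfrac t2z'+O(\|U\|_{\rm loc}+\mathfrak c\mathfrak n).$$
Both quantities are $O(\varepsilon\langle t\rangle^\delta)$ in $L^2(0,t)$, by (4.7) and the previous step.

We claim that
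$$\|\dot R_j\|_{H^{-2}}\lesssim(\mathfrak c^2+\ell_0)\mathfrak n+\mathfrak c\mathfrak y .$$
In each term, put the dotted factor in $H^{-2}$. Its norm is $O(\mathfrak n)$, and $O(\mathfrak y)$ if it comes from $\Gamma$. The space $H^{-2}$ is preserved by $P$, by $\bar P$, and by multiplication with $C^2$ functions.

An undotted subexpression of degree $d$ is $O(\mathfrak c^d)$ in $C^2$, with one $\mathfrak c$ replaced by $\ell_0$ if it contains $\Gamma$. A logarithm is lost if it contains a projection, which requires $d\ge2$. In $R_j-\mathcal C_j$, a spare factor $\mathfrak c$ absorbs this logarithm. In $\mathcal C_j$, the projected subexpressions are those in (5.5). This proves the claim, and (5.8) completes the proof of (5.6).

*Time derivatives of $\Gamma$.* The first bound in (5.7) follows from (5.1), (5.5) and (5.6). On an interval $I$ of length at least $\eta$, with $\eta\le1$,
$$\sum_{j\le5}\int_I\|\partial_t^j\Gamma\|_e\lesssim\eta^{-5}\int_I\|\Gamma\|_e+\eta^{95}\int_I\|\partial_t^{100}\Gamma\|_e .$$
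Use this on intervals of length about $\min(1,T)$, with $\eta=C_*^{-1/10}\langle t\rangle^{-1/100}$, and sum. By (4.9), the left side over $[0,T]$ is $O(C_*^{-1/2}\varepsilon_1)$. If $T<C_*^{-1/10}$, it is $O(C_*^{-1/10}\varepsilon_1)$ directly by (4.9). Since $\ell(0)\lesssim\varepsilon$, the second bound in (5.7) follows. ∎

## 6. The energy estimates

Set
$$\mathfrak d=\mathfrak c^2+\ell,\qquad\mathfrak n_1=\mathfrak c\mathfrak n+\ell,\qquad\mathfrak n_2=\mathfrak d\mathfrak n+\ell .$$
Then $\mathfrak d\lesssim\mathfrak c$ and $\mathfrak c\mathfrak n_1\lesssim\mathfrak n_2\lesssim\mathfrak n_1\lesssim\mathfrak n$. The two energy identities below concern $L^2\times H^{1/2}$ solutions of linear systems with $C^{20}$ coefficients. They are justified by Friedrichs' mollifier lemma.

### 6.1. Product estimates

The projection $P$ commutes with the paraproduct $T_u$. Bony's decomposition therefore gives, for $s>0$,
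$$\|P[uv]\|_{H^s}\lesssim\|u\|_{H^s}\|v\|_\infty+\|u\|_\infty\|Pv\|_{H^s}.\tag{6.1}$$
In particular $\|b\|_{H^{N+1/2}}\lesssim\mathfrak n$, by (2.2). Define
$$\|v\|_+=\|Pv\|_{H^N}+\|PD_tv\|_{H^N},\qquad\|v\|_\sharp=\|v\|_++\|\bar v\|_+\approx\|v\|_{H^N}+\|D_tv\|_{H^N}.$$
If $m$ is antiholomorphic, then $PD_tm=P[bm_\alpha]$. So (6.1) and (4.8) give
$$\|m\|_+\lesssim\mathfrak n\|m_\alpha\|_\infty,\qquad\|uv\|_+\lesssim\|u\|_\sharp|v|_1+|u|_1\|v\|_+,\qquad\|Pv\|_\sharp\lesssim\|v\|_++\mathfrak n|v|_2 .\tag{6.2}$$

### 6.2. The coefficients

Let $a=AJ-1$ and $\beta=V+\bar V-b$. The last equation in (2.1) gives
$$a=w+i\partial_\alpha(\Phi_t-VW_t)+i\bar VV_\alpha .$$
Apply $\bar P$ and use that $a$ is real. Together with (2.2), this yields
$$\begin{aligned}a&=-iV\bar V_\alpha+i\partial_\alpha\bar P|V|^2+2\operatorname{Re}\gamma_1,&\gamma_1&=i\partial_\alpha(\Gamma_t-\bar P[\gamma W_t]),\\ \beta&=V\bar Y+m_1+2\operatorname{Re}\gamma,&m_1&=\bar P[\bar VY-V\bar Y].\end{aligned}\tag{6.3}$$
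By the conjugate of (6.1), the functions $\gamma$, $\gamma_1$ and their first three time derivatives are $O(\ell)$ in every $H^s$.

Let $M=\beta_\alpha-2\operatorname{Re}(V_\alpha\bar Y)$ and $\partial_A=A\partial_\alpha$. From $D_tZ=\bar V$ we compute $D_t\log J=M-b_\alpha$, and
$$[D_t,\partial_A]=\mu\partial_A,\qquad\mu=\frac{D_ta}{1+a}-M,\qquad\eta:=D_t\bar Y+\bar V_\alpha=\frac M{\bar Z_\alpha}+(1-J^{-1})\bar V_\alpha .$$

**Lemma 6.1.** *We have $|(a,\beta_\alpha,M,\eta)|_3+|\mu|_2\lesssim\mathfrak d$. Moreover,*
$$\|A-1\|_{H^N}+\|V\|_\sharp+\|b\|_\sharp\lesssim\mathfrak n,$$
$$\|D_tV-iw\|_{H^N}+\|a\|_\sharp+\|\beta\|_\sharp+\|\beta\|_{H^{N+1/2}}+\|\mu\|_{H^N}+\|\eta\|_+\lesssim\mathfrak n_1 .$$

*Proof.* The first bound follows from (6.3) and the second inequality in (4.8).

Since $P\bar V_\alpha=\bar\gamma_\alpha$, (6.1) gives $\|a\|_{H^N}+\|\beta\|_{H^{N+1/2}}\lesssim\mathfrak n_1$. This controls $A-1$ and $D_tV=i(Y-a+aY)$, and hence $\|V\|_\sharp$.

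By (6.2), $\|\bar Y\|_++\|\bar V_\alpha\|_+\lesssim\mathfrak n_1$, and then $\|V\bar Y\|_++\|V\bar V_\alpha\|_+\lesssim\mathfrak n_1$. As $a$ and $\beta$ are real, (6.3) bounds $\|a\|_\sharp$ and $\|\beta\|_\sharp$, and hence $\|b\|_\sharp$.

Next, $PM=P[V\bar Y_\alpha-Y\bar V_\alpha]+\bar\gamma_\alpha$ is $O(\mathfrak n_1)$ in $H^N$. So is $\mu$. Finally, apply (6.2) to $\eta=\bar Y_t+b\bar Y_\alpha+\bar V_\alpha$. ∎

### 6.3. The Sobolev norm

Let $\mathcal P=D_t^2+i\partial_A$. For antiholomorphic $m$,
$$P\mathcal Pm=P[2bm_{t\alpha}+b^2m_{\alpha\alpha}+(D_tb+i(A-1))m_\alpha].$$
Hence, by (6.1),
$$\|P\mathcal Pm\|_{H^N}\lesssim\mathfrak n|m_\alpha|_1 .\tag{6.4}$$
The same bound holds for $\bar P\mathcal Pm$ when $m$ is holomorphic.

**Lemma 6.2.** *The holomorphic function $\Theta=PD_tW$ satisfies*
$$\|\Theta+V\|_{H^{N+1/2}}+\|D_t\Theta+iw\|_{H^N}\lesssim\mathfrak n_1,$$
$$\|P\mathcal P\Theta\|_{H^N}\lesssim\mathfrak n_2,\qquad\|\bar P\mathcal P\Theta\|_{H^N}\lesssim\mathfrak c\mathfrak n,\qquad\|\partial_\alpha\mathcal P\Theta\|_\infty\lesssim\mathfrak d .$$

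*Proof.* Write $\Theta=D_tW-m_2=\beta-V-m_2$, with $m_2=\bar P[bw]$. Applying (6.1) and (6.2) to $\bar m_2=P[b\bar w]$ gives $\|m_2\|_{H^{N+1/2}}+\|m_2\|_\sharp\lesssim\mathfrak n_1$. With Lemma 6.1, this proves the first line.

We have $W+\bar Z=\alpha+X$, $D_t(\alpha+X)=\beta$ and $\mathcal P\bar Z=i$. Therefore
$$\mathcal PW=D_t\beta+i(a-A|w|^2).$$
Insert (6.3) and use the identity $(D_tV)\bar Y-iA|w|^2=-ia\bar Y$. We obtain
$$\mathcal PW=-ia\bar Y+V\eta+b\,\partial_\alpha m_1+\big(\partial_tm_1-\partial_\alpha\bar P|V|^2\big)+2\operatorname{Re}D_t\gamma+2i\operatorname{Re}\gamma_1 .$$
The first three terms are $O(\mathfrak n_2)$ in $\|\cdot\|_+$, by (6.2) and Lemma 6.1. So is the bracket, which is antiholomorphic and has derivative $O(\mathfrak c^2)$. The last two terms are $O(\ell+\ell\mathfrak n)$ in $\|\cdot\|_\sharp$. Thus $\|\mathcal PW\|_+\lesssim\mathfrak n_2$. The same formula gives $|\partial_\alpha\mathcal PW|_1\lesssim\mathfrak d$.

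The second line now follows from (6.4) and
$$\mathcal P\Theta=D_t\mathcal PW-i\mu Aw-\mathcal Pm_2 .\qquad∎$$

We use Moser's inequality in the form
$$\Big\|\prod_i\partial^{j_i}u_i\Big\|_{H^s}\lesssim\sum_i\|u_i\|_{H^{N-1+s}}\prod_{l\ne i}\|u_l\|_\infty,\qquad\sum_i j_i=N-1,\quad s\in\{0,\tfrac12\}.$$
Apply it to $\partial_A^Nf$ and to $[D_t,\partial_A^N]f=\sum_{j<N}\partial_A^j(\mu\partial_A^{N-j}f)$, with factors $A-1$, $\mu$ and $f_\alpha$. This gives
$$\|(\partial_A^N-\partial^N)f\|_{H^s}\lesssim\mathfrak c\|f\|_{H^{N+s}}+\mathfrak n\|f_\alpha\|_\infty,$$
$$\|[D_t,\partial_A^N]f\|_{H^s}\lesssim\mathfrak d\|f\|_{H^{N+s}}+\mathfrak n_1\|f_\alpha\|_\infty .$$
By Lemma 6.2, the functions $\theta_0=\partial_A^N\Theta$ and $\theta_1=\partial_A^ND_t\Theta$ satisfy
$$\theta_0=-\partial^NV+O_{H^{1/2}}(\mathfrak n_1),\qquad A^{-1}\theta_1=-i\partial^Nw+O_{L^2}(\mathfrak n_1),\tag{6.5}$$
and
$$D_t\theta_0=\theta_1+e_0,\qquad D_t\theta_1+i\partial_A\theta_0=\partial^N\bar P\mathcal P\Theta+e_1,\qquad\|e_0\|_{H^{1/2}}+\|e_1\|_2\lesssim\mathfrak n_2 .$$
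The energy $\mathcal E=\int A^{-1}|\theta_1|^2+i\bar\theta_0\partial_\alpha\theta_0$ therefore obeys
$$\mathcal E'=-\int\frac\mu A|\theta_1|^2+2\operatorname{Re}\int\Big(\frac{\bar\theta_1}A(\partial^N\bar P\mathcal P\Theta+e_1)+i\bar e_0\partial_\alpha\theta_0\Big).$$
The function $\partial^N\bar P\mathcal P\Theta$ is orthogonal to $\partial^Nw$. By (6.5), its contribution is $O(\mathfrak c\mathfrak n\mathfrak n_1)$. Hence $|\mathcal E'|\lesssim\mathfrak n\mathfrak n_2$.

Also by (6.5), $\mathcal E=\|\partial^Nw\|_2^2+\|\Lambda\partial^NV\|_2^2+O(\mathfrak n\mathfrak n_1)$. By (5.7),
$$\mathfrak n\mathfrak n_1+\int_0^t\mathfrak n\mathfrak n_2\lesssim C_*^{-1/10}\mathfrak n^2 .$$
Low frequencies are controlled by (5.6), since $V=q+O_{L^2}(\mathfrak n_1)$. We conclude that
$$\|W\|_{H^{N+1}}+\|V\|_{H^{N+1/2}}+\|\Lambda Q\|_2+\mathfrak m\lesssim C_*^{-1/20}\mathfrak n .\tag{6.6}$$

### 6.4. The weighted norm

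Let $p=Pr$, $\varrho=P\rho$ and $\mathcal E_0=\frac12\int(A\rho^2+|\Lambda r|^2)$. By (2.5) and the identity $r_\alpha|D|r=-2\operatorname{Im}p_\alpha^2$,
$$\mathcal E_0'=\frac12\int\mu A\rho^2+\int A\rho\,\mathsf j+2\operatorname{Im}\int b\,p_\alpha^2 .$$

*The obstacle term.* The output frequency in $\bar P[\gamma\dot W]$ is at most the frequency of $\gamma$. Hence $\mathsf j=-2\operatorname{Im}\dot\Gamma_\alpha+O_{L^2}(\ell\mathfrak n)$. Also $A\rho=\operatorname{Im}\dot W+O_{L^2}(\mathfrak c\mathfrak n)$. By (4.11),
$$\Big|\int A\rho\,\mathsf j\Big|\lesssim\mathfrak y^2+\mathfrak c\mathfrak n\mathfrak y+\ell\mathfrak n^2 .$$

*The cubic term.* The frequencies of two holomorphic functions $v_1,v_2$ have the same sign, so
$$\Big|\int uv_1v_2\Big|\lesssim\|u\|_{C^5}\|v_1\|_{H^{-2}}\|v_2\|_{H^{-2}}.\tag{6.7}$$
The integral vanishes if $u$ is holomorphic. Since $b=F+\bar q+O_{C^5}(\mathfrak d)$, we may replace $b$ by $\bar q$ at the cost of $O(\mathfrak d\mathfrak n^2)$.

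Up to errors $O_{C^5}(\mathfrak d)$, we have $q_t=iw$ and $w_t=-q_\alpha$. Up to errors $O_{H^{-2}}(\mathfrak c\mathfrak n+\mathfrak y)$, we have $p_{\alpha t}=-\varrho_\alpha$ and $\varrho_t=ip_\alpha$. Using (6.7) and one integration by parts,
$$\frac d{dt}\operatorname{Re}\int(2\bar q\varrho p_\alpha+\bar w\varrho^2)=-2\operatorname{Im}\int\bar qp_\alpha^2+O(\mathfrak d\mathfrak n^2+\mathfrak c\mathfrak n\mathfrak y).$$
The integral on the left is $O(\mathfrak c\mathfrak n^2)$. Adding its real part to $\mathcal E_0$ gives an energy whose derivative is $O(\mathfrak d\mathfrak n^2+\mathfrak c\mathfrak n\mathfrak y+\mathfrak y^2)$. By (5.6)–(5.8),
$$\|(\rho,\Lambda r)\|_2^2\lesssim\varepsilon^2\langle t\rangle^{2\delta}+\varepsilon_1\mathfrak n^2 .$$
Together with (5.6) and (6.6), this improves (4.5).

## 7. Fourier $L^\infty$ estimates and asymptotics

For $t\le1$, (6.6) already improves (4.6). Let $t\ge1$ and $\lambda_*=\max(\lambda,1/\lambda)$. In this section $C$ denotes absolute exponents.

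### 7.1. The asymptotic equation

By (5.5), the term $\mathcal C_1$ and the last two terms of $\mathcal C_2$ are $O_{H^1}(\varepsilon_1^3t^{-11/10})$. In the other terms of $\mathcal C_2$, we replace each factor by its approximation in (5.4). This gives $\mathcal C_2=P\mathsf C+O_{L^2}(\varepsilon_1^3t^{-11/10})$, where
$$\mathsf C=ik^2|\mathsf W|^2\mathsf W+3ik^2\mathsf W^3+ik^2|\mathsf W|^2\bar{\mathsf W}.$$

Pair (5.2) with $\mathcal I_\pm\chi$, where $\chi$ is supported in $k\sim\lambda$. The outer $P$ drops out. Since $\|\mathsf C\|_1\lesssim\mathfrak n^3t^{-1/2}$, Lemma 3.3 allows us to replace $\Lambda\mathcal I_\pm\chi$ by $\mathcal M_\pm(\sqrt k\chi)$.

Now change variables from $\alpha$ to $k$. On $\pm\alpha>0$ we have $\mathsf W=\frac12\mathcal M_\pm f_\pm$ and $|\mathsf W|^2=k^{3/2}|f_\pm|^2/t$. The last two terms of $\mathsf C$ produce integrals with phase $e^{it\sqrt k}$ or $e^{-it\sqrt k}$. One integration by parts bounds them by $\lambda_*^C\mathfrak n^3t^{-2}\|\chi\|_*$. Using also (4.12), we find
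$$\Big|\Big\langle\partial_tf_\pm\mp\frac i{2t}k^4|f_\pm|^2f_\pm,\chi\Big\rangle\Big|\lesssim\lambda_*^C(\varepsilon_1^2t^{-11/10}+\ell_0)\|\chi\|_* .\tag{7.1}$$

### 7.2. Convergence of the modified profile

Let
$$\Psi_\pm=\frac{k^4}2\int_1^t|f_\pm|^2\frac{ds}s,\qquad f_\pm^\flat=e^{\mp i\Psi_\pm}f_\pm,\qquad\Delta=\varphi_\lambda\big(f^\flat_\pm(t')-f^\flat_\pm(t)\big),$$
where $t\le t'\le\min(2t,T)$. By (5.3), $\|\varphi_\lambda\Psi_\pm\|_*\lesssim\lambda_*^C\mathfrak n^2$ and $\|\Delta\|_*\lesssim\lambda_*^C\varepsilon_1t^{3\delta}$.

Integrate (7.1) over $[t,t']$ with $\chi=\varphi_\lambda e^{\pm i\Psi_\pm}\Delta$. By (5.7),
$$\|\Delta\|_2^2\lesssim\lambda_*^C\varepsilon t^{-1/20+2\delta}\|\Delta\|_* .$$
Since $\|\Delta\|_\infty^2\lesssim\lambda^{-1}\|\Delta\|_2\|\Delta\|_*$, it follows that
$$\|\Delta\|_\infty\lesssim\lambda_*^CC_*^{-1/4}\varepsilon_1t^{-1/80+3\delta}.$$
On the other hand, (5.3) gives $\|\Delta\|_\infty\lesssim\mathfrak n\lambda^{-1/2}\langle\lambda\rangle^{2-N/2}$.

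Take a geometric mean of these two bounds, with a small absolute weight $\vartheta$ on the first. Set $\|f\|_{\mathcal Z}=\sup k^{5/8}\langle k\rangle^{403}|f|$. If $\delta\ll\vartheta$, we obtain
$$\|f_\pm^\flat(t')-f_\pm^\flat(t)\|_{\mathcal Z}\lesssim C_*^{-\vartheta/4}\varepsilon_1t^{-\vartheta/100}.\tag{7.2}$$
At $t=1$, (6.6) gives $\|f_\pm\|_{\mathcal Z}\lesssim(\mathfrak m\mathfrak n)^{1/2}\lesssim C_*^{-1/40}\varepsilon_1$. Summing (7.2) over dyadic times,
$$\langle k\rangle^{401}|\mathsf W|\lesssim C_*^{-\vartheta/4}\varepsilon_1t^{-1/2}\min(k^{1/8},k^{-1}).\tag{7.3}$$
With (5.4) and (6.6), this improves (4.6) and proves Proposition 4.1(i).

For a global solution, (7.2) shows that $f_\pm^\flat$ converges in $\mathcal Z$, at a polynomial rate, to a limit $f_\pm^\infty$. Consequently $\Psi_\pm-\frac12k^4|f_\pm^\infty|^2\log t$ converges uniformly, at the same rate, to a function $\Psi_\pm^\infty$. Since $h(t,x)=\operatorname{Im}W(t,x)+O(\mathfrak c^2)$, (5.4) gives (1.4), with
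$$\mathcal A(v)=e^{\pm i(\Psi_\pm^\infty(k)-\pi/4)}k^{3/4}f_\pm^\infty(k),\qquad k=\frac1{4v^2},\quad\pm v>0 .$$

## 8. The trapped modes

It remains to prove Proposition 4.1(ii). By (4.4), $z''=\mathsf Lz'+\mathsf s'$. If $z'(T)=0$, then $|z'(t)|\lesssim\int_t^T|\mathsf s'|$. By (4.9), $|\mathsf s'|\lesssim\varepsilon_1^2$ for $t\le1$. It therefore suffices to show that
$$\int_I|\mathsf s'|\,dt\lesssim\varepsilon_1^2t_0^{-3/2+\delta},\qquad I=[t_0,2t_0]\cap[0,T],\quad t_0\ge1 .\tag{8.1}$$

### 8.1. Reduction to local decay

Define
$$\mathfrak x=\|\langle\alpha\rangle^{-5/4}(w,q,F,g)\|_{H^6}+\ell_0+\sup_{\mathcal D_1}|W| .$$
By (4.11), $t\|\partial_t\sigma_0\|_e\lesssim\mathfrak x\mathfrak y$. By (2.4), the other contributions to $\mathsf s$ are real or imaginary parts of integrals
$$\mathcal J=\int\bar Pe\cdot v_1v_2\,H(w,\bar w)\,d\alpha .$$
Here $e\in E$, $H$ is smooth, and each $v_i$ is one of $w,q,F,g$ or a conjugate.

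Write $\frac t2\partial_t=S-\alpha\partial_\alpha$ and integrate by parts in the second term. Both $\bar Pe$ and $(\alpha\bar Pe)_\alpha$ are $O(\langle\alpha\rangle^{-2})$, together with their derivatives. By (2.2), (4.10) and (4.11),
$$\|\langle\alpha\rangle^{-3/4}(v_i,Sv_i)\|_{H^{-6}}\lesssim\mathfrak y+\mathfrak c\mathfrak n .$$
Hence $t|\mathsf s'|\lesssim\mathfrak x(\mathfrak y+\mathfrak c\mathfrak n)$. By Cauchy–Schwarz, (8.1) follows from
$$\|\mathfrak x\|_{L^2(I)}\lesssim\varepsilon_1t_0^{-1/2}.\tag{8.2}$$

### 8.2. Estimate of the differentiated variables

We have $tW_t=2(\dot W+W-\alpha w)$ and $tq_t=2\dot q+q-2\alpha q_\alpha$. Since $\langle\alpha\rangle^{-1/4}\in L^6$ and $\|(w,q_\alpha)\|_3\lesssim\mathfrak c^{1/3}\mathfrak n^{2/3}$,
$$\|\langle\alpha\rangle^{-5/4}(W_t,q_t)\|_{H^{-5}}\lesssim t^{-1}\mathfrak y+\varepsilon_1t^{-10/9}.$$
By (5.1) and (5.5), the same bound holds for $\ell_0$ and $g$. It then holds in turn for
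$$F=-W_t/Z_\alpha,\qquad q=-W_t+2\bar\Gamma_\alpha+N_1,\qquad iw=q_t-\partial_\alpha N_2 .$$
Indeed, (4.13) and (5.5) show that $N_1$ and $\partial_\alpha N_2+2qq_\alpha$ are $O_{L^\infty}(\varepsilon_1^2t^{-10/9})$, and $qq_\alpha$ inherits the bound for $q$.

These weighted $H^{-5}$ norms are thus $O(\varepsilon_1t_0^{-11/18})$ in $L^2(I)$. The $H^N$ norms are $O(\varepsilon_1t_0^{1/2+\delta})$ in $L^2(I)$. Interpolating with weight $11/(N+5)$ bounds the weighted $H^6$ norms by $\varepsilon_1t_0^{-3/5}$ in $L^2(I)$.

### 8.3. Estimate of $W$ near the obstacle

By Cauchy's formula,
$$\sup_{\mathcal D_1}|W-\tilde W|\lesssim\mathfrak c\int\frac{|w|}{\langle\alpha\rangle}\,d\alpha\lesssim\frac{\varepsilon_1^2}t .$$
Here we used (5.4) and (7.3) for $|\alpha|\le t^2$, and the $L^2$ bound for $|\alpha|>t^2$. No logarithm appears, because $\min(k^{1/8},k^{-1})$ is integrable against $dk/k$.

We split $\tilde W$ smoothly at frequency $\lambda_0\sim t_0^{-8/5}$. By (1.2) and Lemma 3.1, the data are integrable. Integrating (5.2) and using (4.12) gives $|f_\pm|\lesssim\varepsilon_1t^{1/2+2\delta}$ for $k\lesssim1$. Hence
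$$\|P_{<\lambda_0}\tilde W\|_\infty\lesssim\varepsilon_1t^{-11/10+2\delta}.$$

For the higher frequencies we use
$$i\tilde W=t^{-1}\big(2\dot{\tilde Q}+3\tilde Q-2\alpha\tilde Q_\alpha\big)-R_2 .$$
Evaluation on $\partial\mathcal D_2$ gains a factor $e^{-c\lambda}$ at frequency $\lambda$. By the $\mathcal Y$ bounds in (5.6), $P_\lambda$ of the bracket is $O(\varepsilon t_0^\delta\lambda^{-1/4}e^{-c\lambda})$ in $L^2(I\times\partial\mathcal D_2)$. Summing over $\lambda\ge\lambda_0$, and using (4.13) for $R_2$, we get
$$\Big\|\sup_{\mathcal D_1}|\tilde W|\Big\|_{L^2(I)}\lesssim\varepsilon_1t_0^{-3/5+2\delta}.$$
This proves (8.2), and completes the proofs of Proposition 4.1 and Theorem 1.1. ∎
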